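\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem*{mainlemma}{Main Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}

\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Robust sensitive dependence of Gibbs measures]{Robust sensitive dependence of Gibbs measures \\ for finite-range interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\ge2$ we construct an open set of nearest-neighbor interactions on a finite alphabet, each of which is chaotic and sensitive at low temperatures.
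Along any prescribed sequence of temperatures going to zero, the Gibbs measures of almost every interaction in this set diverge, and so do those of a generic one.
This holds for all choices of Gibbs measures, translation invariant or not.
There is also such an open set in the space of all interactions of a given range on a given alphabet, for all but finitely many choices of the range and of the size of the alphabet.
In these examples the phase of the system is decided by the parity of the integer closest to a fixed multiple of the inverse temperature.
\end{abstract}

\maketitle

\section{Introduction}
When a lattice system is cooled, its Gibbs measures need not settle on a ground state.
Van~Enter and Ruszel discovered this ``chaotic temperature dependence'' for continuous spins~\cite{vER07}.
For finite alphabets it was found by Chazottes and Hochman, with a Lipschitz potential in dimension~$1$ and with a finite-range interaction in dimensions $d\ge3$~\cite{CH10}; see also~\cite{BGT18}.
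Coronel and Rivera-Letelier then exhibited ``sensitive dependence'': there is an interaction that can be made to diverge along any prescribed sequence of temperatures going to zero, by an arbitrarily small perturbation~\cite{CR15}.
For finite alphabets their result~\cite[Theorem~B]{CR15} concerns one specially built Lipschitz potential.
The potential and its perturbations have infinite range, and only translation invariant Gibbs measures are controlled.

The purpose of this paper is to remove these three restrictions in every dimension $d\ge2$.
We show that sensitive dependence occurs throughout an open set of interactions of fixed finite range, even of nearest-neighbor interactions, and for all Gibbs measures.
In dimension~$1$ this is impossible, since by a theorem of Br\'emont the Gibbs measures of every finite-range interaction converge~\cite{Bre03}.

Several results on finite-range interactions have appeared since~\cite{CR15}.
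Chaotic examples in dimension~$2$ were given by Chazottes and Shinoda~\cite{CS20} and by Barbieri, Bissacot, Dalle Vedove and Thieullen~\cite{BBDT22}.
Gayral, Sablik and Taati characterized, up to computable affine homeomorphism, the accumulation sets of uniformly chaotic models with computable interactions~\cite{GST23}.
Gayral and Sablik constructed a finite-range potential whose small perturbations realize every connected $\Pi_2$-computable accumulation set~\cite{GS25}.
All of these works embed Turing machines in tilings, and all deal with translation invariant Gibbs measures.
Chazottes and Shinoda leave open whether their example is sensitive, and what happens to the other Gibbs measures~\cite[\S1.3]{CS20}.
Gayral and Sablik list as open the typicality of chaotic behavior among finite-range interactions, and the existence of a robust model~\cite[\S1.2]{GS25}.
In the different setting of quadratic-like maps, sensitive dependence is known for an open set of families~\cite{CR23}.

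\subsection{Finite-range interactions}
Let $d\ge2$, let~$F$ be a finite set with at least~$2$ elements, put $\Sigma:=F^{\Z^d}$, and let~$\sigma$ be the action of~$\Z^d$ on~$\Sigma$ by translations.
Distances in~$\Z^d$ are measured in the sup-norm, $e_1,\ldots,e_d$ is the canonical basis, and $B_r:=\{-r,\ldots,r\}^d$.
For $r\ge1$, denote by~$\sI(F,r)$ the finite-dimensional space of functions $\Phi\colon\Sigma\to\R$ that depend only on the coordinates in~$B_r$, with the sup-norm.
Its elements are the \emph{interactions of range~$r$}.
The \emph{nearest-neighbor} interactions are those of the form $\Phi(\theta)=\sum_{k=1}^d\Phi_k(\theta_0,\theta_{e_k})$.
For a finite subset~$V$ of~$\Z^d$, put
$$ H_V(\theta):=\sum_{x\,:\,(x+B_r)\cap V\ne\emptyset}\Phi(\sigma^x\theta). $$
A probability measure on~$\Sigma$ is a \emph{Gibbs measure for~$\beta\cdot\Phi$} if for every finite~$V$ the conditional law of~$\theta|_V$, given the other coordinates, is proportional to $\exp(-\beta H_V)$; see~\cite{Geo11}.
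We do not assume it is translation invariant.

Let $(\beta_\ell)_{\ell\in\N}$ be a sequence of positive numbers tending to~$+\infty$.
We say that~$\Phi$ \emph{diverges along}~$(\beta_\ell)_{\ell\in\N}$ if no sequence of Gibbs measures~$\rho_\ell$ for~$\beta_\ell\cdot\Phi$ converges in the weak* topology.
Following~\cite{CR15}, $\Phi$ is \emph{chaotic} if it diverges along some such sequence.
It is \emph{sensitive} if, for every such sequence, it is a limit in~$\sI(F,r)$ of interactions that diverge along that sequence.

\begin{theoalph}[Robust sensitive dependence]
\label{t:main}
Let $d\ge2$.
For all but finitely many pairs $(|F|,r)$ with $|F|\ge2$ and $r\ge1$, there is a nonempty open subset~$\sU$ of~$\sI(F,r)$ with the following properties.
\begin{enumerate}
\item Every interaction in~$\sU$ is chaotic and sensitive.
\item For every sequence $\beta_\ell\to+\infty$ and every linear subspace~$\sL$ of~$\sI(F,r)$ that meets~$\sU$, the interactions that diverge along~$(\beta_\ell)_{\ell\in\N}$ form a residual subset of full Lebesgue measure of $\sU\cap\sL$.
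\end{enumerate}
Moreover, if~$|F|$ is sufficiently large in terms of~$d$ and~$r$, then~$\sU$ contains nearest-neighbor interactions.
\end{theoalph}

In particular the theorem applies to $F=\{0,1\}$ for every large~$r$.
Taking for~$\sL$ the line spanned by~$\Phi$, we see that a small rescaling of~$\Phi$ is enough to produce divergence along any given sequence.
Taking for~$\sL$ the nearest-neighbor interactions, we obtain the open set announced above.
The theorem is optimal in several respects, see Remark~\ref{r:optimal}.
We do not determine whether there actually are exceptional pairs~$(|F|,r)$.

Theorem~\ref{t:main} is a simple consequence of the following description of the low-temperature phases.
We identify the signs~$\pm$ with~$\pm1$.

\begin{mainlemma}
For~$d$, $F$ and~$r$ as in Theorem~\ref{t:main}, there are a nonempty open subset~$\sU$ of~$\sI(F,r)$, a linear form~$\kappa$ on~$\sI(F,r)$ that is positive on~$\sU$, and disjoint clopen subsets~$U^+$ and~$U^-$ of~$\Sigma$, such that the following holds.
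For every~$\Phi$ in~$\sU$ and~$\eta$ in $(0,\frac12)$ there is $\beta_0>0$ such that, if $\beta\ge\beta_0$ and~$q$ is an integer with
$$ |\beta\kappa(\Phi)-q|\le\tfrac12-\eta, $$
then every Gibbs measure~$\rho$ for~$\beta\cdot\Phi$ satisfies
$$ \rho(U^s)\ge1-e^{-\beta},\qquad\text{where } s:=(-1)^q. $$
If~$|F|$ is sufficiently large in terms of~$d$ and~$r$, then~$\sU$ contains nearest-neighbor interactions.
\end{mainlemma}

\subsection{Strategy and organization}
In~\S\ref{s:grid} we introduce a model whose relevant configurations are square grids.
The horizontal lines of a grid carry entropy and its corners cost energy.
The best mesh~$q$ is proportional to~$\beta$, and a sign, constant across the lattice, records the parity of~$q$.
The entropy comes from duplicating a symbol, as in~\cite{CH10}.

A perturbation of this model could favor one of the signs, or give an energy to the lines.
To prevent this, in~\S\ref{s:encoding} we encode it so that an interaction of range~$r$ can enforce its rules, but can measure nothing in its bulk except the number of corners.
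Macro-tiles with coordinates and wires are standard, see for example~\cite{DRS12}.
Storing a state in the relative position of a fixed stock of pieces is reminiscent of Ollinger's polyomino tilings~\cite{Oll09}.

In~\S\ref{s:gibbs} we prove the Main Lemma and Theorem~\ref{t:main}.
We use a Peierls argument in a box of size polynomial in~$\beta$, and a density estimate of the kind used for minimal surfaces, see~\cite{Giu84}.

\section{The grid model}
\label{s:grid}
A \emph{bond} is a pair $\{x,x+e_k\}$, and its two sites are \emph{adjacent}.
For a finite subset~$S$ of~$\Z^d$, denote by~$\partial S$ the set of bonds with exactly one site in~$S$.

A \emph{rule} consists of a finite set~$A$ of \emph{letters}, two further symbols~$*_+$ and~$*_-$ called \emph{voids}, and relations $R_1,\ldots,R_d$ on $A\cup\{*_+,*_-\}$, such that $(*_s,*_{s'})\in R_k$ if and only if $s=s'$.
A pattern~$\omega$ in~$A^S$ is \emph{admissible} if $(\omega_x,\omega_{x+e_k})\in R_k$ whenever~$x$ and~$x+e_k$ are in~$S$.

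We now define the \emph{grid rule}.
Its letters are the tuples $a=(u,v,g,g',p,\varepsilon,\varsigma)$ in $\{0,1\}^6\times\{+,-\}$ such that
$$ u=1\Rightarrow g=p=0,\qquad (u,v)=(0,1)\Rightarrow g=1,\qquad v=0\Rightarrow\varepsilon=0. $$
The letter~$a$ has \emph{sign}~$\varsigma$.
It is a \emph{wall} if $v=1$, and a \emph{corner} if $u=v=1$.
The pairs~$(a,*_s)$ and~$(*_s,a)$ are in~$R_k$ if and only if~$a$ has sign~$s$.
A pair of letters~$(a,\tilde a)$ is in~$R_k$ if and only if $\tilde\varsigma=\varsigma$ and, in addition:
\begin{itemize}
\item for $k=1$: $\tilde v=v$ and $\tilde g'=g$; if $\tilde u=0$, then $\tilde p=1-p$; and if $\tilde u=1$, then $\varsigma=(-1)^{p+1}$;
\item for $k=2$: $\tilde u=u$; if $\tilde v=1$, then $g=0$; and if $\tilde u=\tilde v=0$, then $\tilde g=g'$.
\end{itemize}
We call~$e_1$ horizontal and~$e_2$ vertical.

For $q\ge2$, let~$\omega^q$ be the following configuration.
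At a site whose first two coordinates have residues~$i$ and~$j$ in $\{0,\ldots,q-1\}$ modulo~$q$, put
$$ u=\one_{i=0},\quad v=\one_{j=0},\quad g=\one_{j<i},\quad p\equiv i \bmod 2,\quad \varepsilon=0,\quad \varsigma=(-1)^q, $$
and let~$g'$ be the value of~$g$ at the site to the left.
This configuration is admissible.
Its walls have density~$1/q$ and its corners have density~$1/q^2$.

\begin{lemm}
\label{l:grid}
Let~$\eta$ be in $(0,\frac12)$.
Let~$b$ be sufficiently large in terms of~$\eta$, and let~$q$ be an integer with $|2b/\log2-q|\le\frac12-\eta$.
Put
$$ f:=\frac{\log2}{q}-\frac{b}{q^2}\quad\text{and}\quad s:=(-1)^q. $$
For a pattern~$\omega$, let~$N(\omega)$ be its number of corners and~$M(\omega)$ its number of letters of sign~$-s$.
Then $0<f\le1$, and for every finite subset~$S$ of~$\Z^d$ we have, with both sums over admissible patterns on~$S$,
\begin{align}
\label{e:grid upper}
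\sum_{\omega}\exp\left(-bN(\omega)+b^{-4}M(\omega)\right)&\le\exp\left(f|S|+30b|\partial S|\right),\\
\label{e:grid lower}
\sum_{\omega\,:\,M(\omega)=0}\exp(-bN(\omega))&\ge\exp(f|S|).
\end{align}
\end{lemm}

\begin{proof}
Let~$W(\omega)$ be the number of walls of~$\omega$.
The bit~$\varepsilon$ can be chosen freely at each wall.
The average of $W\log2-bN$ over the restrictions to~$S$ of the translates of~$\omega^q$ is~$f|S|$.
Choosing a translate that attains at least this average, and summing over~$\varepsilon$, gives~\eqref{e:grid lower}.

We prove~\eqref{e:grid upper} in four parts.

\partn{1}
Put $\xi:=2b/\log2$, and for $n\ge1$ put
$$ f_n:=\frac{\log2}{n}-\frac{b}{n^2}=\frac{(\log2)^2}{4b}-b\left(\frac1n-\frac1\xi\right)^2. $$
For large~$b$ we have $\frac1{9b}\le f=f_q\le1$.
If $n\ne q$, then $|n-\xi|\ge\frac12+\eta$, so
$$ f-f_n\ge b\left(\frac{(\frac12+\eta)^2}{\xi^2(\xi+1)^2}-\frac{(\frac12-\eta)^2}{\xi^2(\xi-1)^2}\right)=(2\eta+o(1))\,b\,\xi^{-4}. $$
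Thus, for large~$b$,
\begin{equation}
\label{e:gap}
f_n\le f-b^{-4}\ \text{ for all } n\ne q,\qquad\text{and}\qquad f-b^{-4}\ge f/2.
\end{equation}

\partn{2}
Fix an admissible pattern~$\omega$ on~$S$.
Split its walls into maximal horizontal intervals, and cut these immediately to the left of each corner.
Put $n_0:=\lceil2/f\rceil$, and cut each resulting interval of length at least~$n_0$ further, into intervals with lengths in $[n_0,2n_0)$.
Call the intervals so obtained \emph{segments}.
A segment has length less than~$2n_0$, and only its first site can be a corner.
For a segment~$I$ of length~$n$, let~$T_I$ be the $n\times n$ square, parallel to~$e_1$ and~$e_2$, whose bottom row is~$I$.

We claim that if the lowest~$h$ rows of~$T_I$ are contained in~$S$, then they contain no wall outside~$I$.
Use coordinates $(i,t)\in\{0,\ldots,n-1\}^2$ on~$T_I$.
In these~$h$ rows we have $u=0$ for $i\ge1$.
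We show by induction on $t<h$ that $g(i,t)=1$ for all $i>t$, and that row~$t$ has no wall if $t\ge1$.
For $t=0$ this follows from the conditions on letters.
Suppose it holds for~$t$, and that $t+1<h$.
Then $g(n-1,t)=1$, so $(n-1,t+1)$ is not a wall.
Since~$v$ is constant along rows, row~$t+1$ has no wall.
Hence $g(i,t+1)=g'(i,t)=g(i-1,t)=1$ for $i>t+1$.
This proves the claim.

\partn{3}
Call a segment~$I$ \emph{exceptional} if one of its two horizontal neighbors is outside~$S$, or if $T_I\not\subset S$.
In the first case, assign to~$I$ a horizontal bond of~$\partial S$ with a site in~$I$.
Otherwise, take the lowest row of~$T_I$ that is not contained in~$S$, and assign to~$I$ a vertical bond of~$\partial S$ joining this row to the one below.
By the claim, descending from this bond we first meet a wall in~$I$.
So the assignment is injective, and there are at most~$|\partial S|$ exceptional segments.
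For the same reason, the squares~$T_I$ of the other segments are pairwise disjoint.

Give each site of~$S$ the weight~$f$ if its sign is~$s$, and the weight $f-b^{-4}$ otherwise.
Let~$I$ be a non-exceptional segment of length~$n$.
The sign is constant on~$T_I$.
If $n\ge n_0$, then $n\log2\le fn^2/2$, which is at most the weight of~$T_I$ by~\eqref{e:gap}.
If $n<n_0$, then both the first site of~$I$ and the site following~$I$ are corners.
The rule for~$p$ then shows that the sign on~$T_I$ is~$(-1)^n$.
So, again by~\eqref{e:gap}, $n\log2-b=f_nn^2$ is at most the weight of~$T_I$.
Summing over all segments, we obtain
\begin{equation}
\label{e:pointwise}
W(\omega)\log2-bN(\omega)\le f|S|-b^{-4}M(\omega)+(2n_0\log2)|\partial S|.
\end{equation}

\partn{4}
If the left and the lower neighbor of a site are in~$S$, then their letters determine all the components at that site except~$\varepsilon$.
At most~$|\partial S|$ sites of~$S$ lack one of these neighbors.
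So there are at most~$|A|^{|\partial S|}$ ways to choose the components other than~$\varepsilon$ on~$S$, and each gives~$2^W$ patterns.
Since $2n_0\log2+\log|A|\le30b$ for large~$b$, inequality~\eqref{e:grid upper} follows from~\eqref{e:pointwise}.
\end{proof}

\section{Encoding the grid model}
\label{s:encoding}
A \emph{box} is a product of~$d$ finite intervals of~$\Z$.
If a box~$Q$ has sides $L_1,\ldots,L_d$, put
$$ Q_z:=Q+(L_1z_1,\ldots,L_dz_d)\ \text{ for } z\in\Z^d,\qquad Q_S:=\bigcup_{z\in S}Q_z\ \text{ for } S\subset\Z^d. $$
Given a rule, a \emph{$Q$-packing} is a partition of~$\Z^d$ into translates of~$Q$ labeled by letters, called \emph{tiles}, and single sites labeled by voids, with the following property.
Whenever~$x$ and~$x+e_k$ lie in different pieces, the labels of these pieces form a pair in~$R_k$; and if both pieces are tiles, then they share a full face.
Thus each face of a tile is either shared with another tile, or is bordered entirely by voids of a single sign.

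For the grid rule, all the pieces of a packing have the same sign, which we call the sign of the packing.
Replacing any collection of tiles by voids of that sign gives another packing.

This section is devoted to the following proposition.

\begin{prop}
\label{p:encoding}
Let $d\ge2$.
For all but finitely many pairs~$(|F|,r)$ there are a box~$Q$, distinct patterns~$P_a$ in~$F^Q$ indexed by the letters of the grid rule, two symbols of~$F$ representing the voids, and functions $\Theta\colon\Sigma\to\{0,\ldots,d\}$ and $\Xi\colon\Sigma\to\{0,1\}$ in~$\sI(F,r)$, with the properties below.
Call a configuration \emph{legal} if it is obtained from a $Q$-packing by writing~$P_a$ on each tile labeled~$a$, and the corresponding symbol on each void.
\begin{enumerate}
\item In a legal configuration, the patterns~$P_a$ occur only on the tiles.
\item A configuration~$\theta$ is legal if and only if $\Theta(\sigma^x\theta)=0$ for all~$x$.
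In this case $\Xi(\sigma^x\theta)=1$ if and only if~$x$ is a void.
\item There are a constant~$C$ and linear forms~$c_0$ and~$c_1$ on~$\sI(F,r)$ such that the following holds.
If~$\omega$ is an admissible pattern on a finite set~$S$, and~$\theta$ shows~$P_{\omega_z}$ on~$Q_z$ for each~$z$ in~$S$, then for every~$\Psi$ in~$\sI(F,r)$,
$$ \Bigl|\sum_{x\,:\,x+B_r\subset Q_S}\Psi(\sigma^x\theta)-c_0(\Psi)|S|-c_1(\Psi)N(\omega)\Bigr|\le C\|\Psi\|\,|\partial S|. $$
\item We have $c_1(\Theta)=c_1(\Xi)=0$, and $c_1(\Psi_*)=1$ for some~$\Psi_*$ with $\|\Psi_*\|=1$.
\end{enumerate}
If~$|F|$ is sufficiently large in terms of~$d$ and~$r$, then~$\Theta$, $\Xi$ and~$\Psi_*$ are nearest-neighbor interactions.
\end{prop}

The proof is given in~\S\ref{ss:proof of encoding}, after two lemmas.
Both use the following construction.
Consider a rule with letters~$A$, a box~$Q'$, and patterns $(P'_a)_{a\in A}$ on~$Q'$ over a new alphabet~$A'$.
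In the \emph{induced rule} on~$A'$, a pair is allowed in direction~$k$ if it consists of two equal voids, or if it occurs in that direction in one of the following places:
\begin{itemize}
\item inside some~$P'_a$;
\item across the common face of~$P'_a$ and~$P'_{\tilde a}$, where $(a,\tilde a)\in R_k$;
\item between a face of~$P'_a$ and a void~$*_s$, where the corresponding pair~$(a,*_s)$ or~$(*_s,a)$ is in~$R_k$.
\end{itemize}
Let~$T$ be any box.
Subdividing the tiles of a $T_{Q'}$-packing into translates of~$T$, labeled according to the patterns~$P'_a$, gives a $T$-packing for the induced rule.
The patterns are \emph{faithful} if, for every~$T$, every $T$-packing for the induced rule is obtained in this way.

\subsection{Hiding the frequencies of letters}

\begin{lemm}
\label{l:letters}
The grid rule has a faithful family of distinct patterns $(P'_a)_{a\in A}$ such that the number of occurrences of each letter in~$P'_a$ depends only on whether~$a$ is a corner.
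Moreover, there is a letter~$y_0$ that occurs exactly once in every~$P'_a$, always at the same site.
There is also a letter~$y_*$ that occurs once in~$P'_a$ if~$a$ is a corner, and does not occur in~$P'_a$ otherwise.
\end{lemm}

\begin{proof}
Put $m:=|A|$, identify~$A$ with $\Z/m\Z$, and put
$$ Q':=\{-m,\ldots,m-1\}\times\{-m,\ldots,m\}^{d-1}. $$
Divide the sites of~$Q'$ on the coordinate axes into~$2d$ \emph{arms} of~$m$ sites each:
$$ I_k^-:=\{te_k:-m\le t\le-1\},\qquad I_1^+:=\{te_1:0\le t\le m-1\}, $$
$$ I_k^+:=\{te_k:1\le t\le m\}\quad\text{for } k\ge2. $$
At the site~$te_k$ of an arm~$I$, let~$P'_a$ have the letter~$(I,a+t)$.
At an off-axis site~$z$, let it have the letter~$z$.
The only exception is $z_*:=e_1+e_2$, where we put~$(z_*,1)$ if~$a$ is a corner and~$(z_*,0)$ otherwise.
Each letter~$(I,\cdot)$ occurs exactly once in each pattern.
So the assertions on frequencies hold with $y_0:=-z_*$ and $y_*:=(z_*,1)$.

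It remains to prove faithfulness.
The \emph{tag} of a letter is its arm~$I$, or its off-axis site~$z$.
The tag of a site of~$Q'$ is the tag of the letters written there.
Fix a $T$-packing for the induced rule.
By the definition of that rule:
\begin{enumerate}
\item[(a)] If a tile has an off-axis tag~$z$ and $z\pm e_k\in Q'$, then its neighbor in direction~$\pm e_k$ is a tile with the tag of $z\pm e_k$.
\item[(b)] If a tile has tag $I=I_k^\pm\ne I_1^+$ and $j\ne k$, then its neighbors in the directions~$e_j$ and~$-e_j$ are tiles with tags in~$I+e_j$ and~$I-e_j$, respectively.
\end{enumerate}
A \emph{copy} is an array of tiles, arranged like the sites of~$Q'$, in which each tile has the tag of its position.

\partn{1}
We show that a tile with an off-axis tag lies in a copy.
If $d\ge3$, the off-axis sites of~$Q'$ form a connected set, so by~(a) all the off-axis positions are correctly filled.
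If $d=2$, then~(a) fills one of the four quadrants.
Suppose a filled quadrant borders an arm $I=I_k^\pm\ne I_1^+$.
By~(a) and~(b), the~$m$ consecutive tiles on the other side of this arm have tags in a translate~$I'$ of~$I$.
In direction~$e_k$, a tile with tag~$z$ in~$I'$ is followed by a tile with tag~$z+e_k$, unless~$z$ is the last site of~$I'$.
In that case it is not followed by a tile with tag in~$I'$.
So these~$m$ tiles are in their correct positions, and~(a) fills the neighboring quadrant.
The arms~$I_2^+$, $I_1^-$ and~$I_2^-$ link all four quadrants, so again all the off-axis positions are correctly filled.

Now~(a) fills all the axis positions except the origin.
The neighbor below the tile at~$e_2$ is a tile with tag~$I_2^+$ or~$I_1^+$.
The first possibility contradicts~(b), since the tile at~$e_1$ has tag~$I_1^+$.
So we have a copy.

\partn{2}
Every tile lies in exactly one copy.
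For off-axis tags this follows from part~1.
For tags $I\ne I_1^+$ it then follows from~(b), since the neighbor given by~(b) belongs to every copy containing the tile.
Finally, the upper neighbor of a tile with tag~$I_1^+$ has tag~$I_2^+$ or a tag in $I_1^++e_2$, and the same argument applies.

The pair of tags $(I_k^+,I_k^-)$ never occurs in direction~$k$ inside a copy, and it is the only pair of arm tags that occurs across a face in that direction.
So inside a copy the second components of the letters increase by~$1$ along the axes.
Hence the copy agrees on the axes with some~$P'_a$.
The letter at~$e_2$ determines the bit at~$z_*$, so the copy shows~$P'_a$ everywhere.

\partn{3}
Suppose two copies touch in direction~$k$.
If one of the touching tiles has an off-axis tag, then the induced rule says that the other has the matching position on the opposite face.
Otherwise the two tiles are the outer ends of~$I_k^+$ and~$I_k^-$.
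In both cases the copies share a full face.
The letters at the outer ends of these arms determine the labels~$a$ and~$\tilde a$ of the copies, so $(a,\tilde a)\in R_k$.
In the same way, if a face is bordered by voids, then the letter at the outer end of the arm shows that the relation~$R_k$ is respected.
So the copies and the voids form a $T_{Q'}$-packing.
\end{proof}

\subsection{Hiding the frequencies of pairs}

\begin{lemm}
\label{l:pairs}
For every rule with letters~$A'$ and every integer $w\ge1$, there is a faithful family of distinct patterns $(P''_y)_{y\in A'}$, on a cube~$Q''$ and over an alphabet~$A''$, with the following properties.
\begin{enumerate}
\item Each~$P''_y$ contains exactly once a letter~$\widehat y$ that occurs in no other pattern.
\item Let~$W$ be a box of diameter at most~$w$, let~$Z$ be the set of~$z$ such that~$Q''_z$ meets~$W$, and let~$\psi$ be a real function on~$(A'')^W$.
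Then there are functions $\psi_z\colon A'\to\R$, for $z\in Z$, that are linear in~$\psi$ and bounded by~$2\|\psi\|$, such that the following holds.
For every admissible pattern~$(y_z)_{z\in Z}$, the value of~$\psi$ on the pattern obtained by writing~$P''_{y_z}$ on each~$Q''_z$ is $\sum_{z\in Z}\psi_z(y_z)$.
\end{enumerate}
\end{lemm}

\begin{proof}
For a large integer~$n$, put $Q'':=\{0,\ldots,n-1\}^d$, and call $\{w,\ldots,n-w-1\}^d$ its \emph{core}.
For each~$k$ and each pair~$(y,\tilde y)$ of letters or voids that is \emph{not} in~$R_k$, choose a line parallel to~$e_k$ through the core.
Since $d\ge2$ and~$n$ is large, we can take parallel lines at mutual distances greater than~$w$.
The part of such a line that is in~$Q''$ and outside the core consists of an \emph{upper} and a \emph{lower wire}.

Each letter of~$P''_y$ records its site~$z$.
In the core it also records~$y$, and on a wire it also records a bit.
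This bit is~$1$ on the upper wires of the pairs~$(y,\cdot)$ and on the lower wires of the pairs~$(\cdot,y)$, and it is~$0$ on all other wires.
The alphabet~$A''$ includes both values of the bit at each site of a wire.
Any letter of the core can serve as~$\widehat y$.

Consider a $T$-packing for the induced rule.
The recorded sites force the tiles to group into complete copies of~$Q''$, and force copies that touch to share a full face.
In each copy, the connected core records a single~$y$, and the core determines the bits along the wires.
So the copy shows~$P''_y$.
Suppose two adjacent pieces, each a copy or a void and not both voids, have labels $(y,\tilde y)\notin R_k$.
On the line of this pair we see the bit~$1$ on each side that is a copy.
The resulting pair of symbols can only be produced by~$(y,\tilde y)$, so the induced rule does not allow it.
This proves faithfulness.

We now prove~(2).
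It is clear if~$W$ lies in a single cube.
Otherwise~$W$ meets no core.
If it meets no wire either, then the pattern on~$W$ does not depend on~$(y_z)_{z\in Z}$.
Suppose that~$W$ meets a wire parallel to~$e_k$.
Then~$W$ can leave the cube of that wire only in direction~$k$.
It follows that~$W$ lies in two cubes adjacent in direction~$k$, and that it meets no wires other than the two facing wires of one line.
Thus~$\psi$ reduces to a function of their bits~$\alpha$ and~$\tilde\alpha$.
Each of these bits depends on the letter of just one cube.
Admissibility gives $\alpha\tilde\alpha=0$, and therefore
$$ \psi(\alpha,\tilde\alpha)=\psi(\alpha,0)+\bigl(\psi(0,\tilde\alpha)-\psi(0,0)\bigr).\qedhere $$
\end{proof}

\subsection{Proof of Proposition~\ref{p:encoding}}
\label{ss:proof of encoding}
Apply Lemma~\ref{l:letters}, and then apply Lemma~\ref{l:pairs} to the induced rule, with a value of~$w$ specified below.
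This gives a rule on~$A''$, with relations~$R''_k$.
For every box~$T$, the $T$-packings for this rule are exactly the subdivisions of the $Q$-packings for the grid rule, where~$Q$ is the union of the translates of~$T$ given by the two subdivisions.
We represent each letter of~$A''$ by a pattern over~$F$ on~$T$, and let~$P_a$ be the resulting pattern on~$Q$.
We do this in two ways.

\partn{1}
\emph{Large alphabets.}
Given~$r$, take $w:=2r$, and suppose $|F|\ge|A''|+2$.
Regard~$A''$ and the voids as symbols of~$F$, and let~$T$ be a single site.
Let~$\Theta(\theta)$ be the number of~$k$ for which $(\theta_0,\theta_{e_k})\notin R''_k$, and let~$\Xi$ be the indicator that~$\theta_0$ is a void.
Property~(2) follows from faithfulness.

\partn{2}
\emph{Large ranges.}
Take $w:=2$, so that~$A''$ depends only on~$d$.
Suppose $r\ge|A''|+6$ and $\{0,1\}\subset F$, and put $T:=\{0,\ldots,r-1\}^d$.
Represent~$*_+$ by~$1$ and~$*_-$ by~$0$.
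Represent the $j$-th letter of~$A''$ by the pattern~$Y_j$ on~$T$ that vanishes everywhere except on the horizontal row through the origin, where it reads $0010\,1^j\,0^{r-4-j}$.
Every row of~$Y_j$ begins and ends with~$00$, and adjacent voids are equal.
So in a legal configuration the horizontal word~$101$ occurs only at its prescribed place in each $T$-tile.
In particular, the patterns~$Y_j$ occur only on the $T$-tiles.

Put $\Theta(\theta):=0$ if~$\theta$ agrees on~$B_r$ with a legal configuration, and $\Theta(\theta):=1$ otherwise.
Let~$\Xi$ be the indicator that no occurrence of any~$Y_j$ covers the origin.
Suppose $\Theta(\sigma^x\theta)=0$ for all~$x$.
Each occurrence of a~$Y_j$ that contains~$x$ or~$x+e_k$ lies in~$x+B_r$, where~$\theta$ agrees with a legal configuration.
So these occurrences are pairwise disjoint, and together with the remaining sites they form a $T$-packing.
Hence~$\theta$ is legal, and property~(2) follows.

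Parts~1 and~2 together cover all but finitely many pairs~$(|F|,r)$.
We use part~1 whenever it applies.

\partn{3}
The remaining properties have the same proof in both cases.
The letter~$\widehat{y_0}$ is represented exactly once in each~$P_a$, always at the same place.
In a legal configuration its representation occurs only on $T$-tiles, so each occurrence of it locates a $Q$-tile.
This gives property~(1).

For property~(3), call \emph{cells} the regions that represent the letters~$y$ of~$A'$.
The $T$-tiles that meet a given window $x+B_r$ are indexed by a box of diameter at most~$w$.
So if the window is contained in~$Q_S$, then Lemma~\ref{l:pairs} writes $\Psi(\sigma^x\theta)$ as a sum of functions of the letters of the individual cells that it meets.
Use the same decomposition for windows that differ by a translation of the lattice of cells.
Let~$\chi(y)$ be the sum of the contributions of a cell with letter~$y$ to all the windows that meet it.
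Then~$\chi$ is linear in~$\Psi$, and the sum in~(3) differs from the sum of~$\chi$ over the cells in~$Q_S$ by at most $C\|\Psi\|\,|\partial S|$.
By Lemma~\ref{l:letters}, the sum of~$\chi$ over~$P'_a$ takes one value~$c_0(\Psi)$ if~$a$ is not a corner, and one value $c_0(\Psi)+c_1(\Psi)$ if it is.
This proves~(3).

By~(3), the spatial average of~$\Psi$ on the legal configuration given by~$\omega^q$ is $(c_0(\Psi)+c_1(\Psi)q^{-2})/|Q|$, for every $q\ge2$.
For~$\Theta$ and~$\Xi$ this average is~$0$.
Let~$\Psi_*$ be the indicator that the representation of~$\widehat{y_*}$ occurs on~$T$.
For~$\Psi_*$ the average is $q^{-2}/|Q|$.
This proves~(4).
In the situation of part~1, the functions~$\Theta$, $\Xi$ and~$\Psi_*$ are nearest-neighbor interactions, so the proof is complete.
\qed

\section{Gibbs measures}
\label{s:gibbs}
Fix the objects given by Proposition~\ref{p:encoding}.
In this section $C,C_1,C_2,\ldots$ denote positive constants that depend only on these objects, and the value of~$C$ may change from line to line.
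For constants $K\ge1$ and $J\ge2K$, to be chosen in this order, put
$$ \sU:=\{J\Theta+K\Xi+\Psi:\|\Psi\|<1,\ c_1(\Psi)>0\}\quad\text{and}\quad\kappa:=\frac{2c_1}{\log2}. $$
The set~$\sU$ is open and contains $J\Theta+K\Xi+\frac12\Psi_*$, and~$\kappa$ is positive on it.

Let~$L$ be the longest side of~$Q$, and put $r_1:=L+r$.
Let~$U^\pm$ be the set of configurations that agree on~$B_{r_1}$ with a legal configuration of sign~$\pm$.
By Proposition~\ref{p:encoding}(1), in a legal configuration the piece containing a site~$x$, and its label, can be read on $x+B_{L-1}$.
So the clopen sets~$U^+$ and~$U^-$ are disjoint.

Fix $\Phi=J\Theta+K\Xi+\Psi$ in~$\sU$, and let~$\eta$, $\beta$, $q$ and~$s$ be as in the Main Lemma, with~$\beta$ large.
Put $b:=\beta c_1(\Psi)\le C\beta$.
Then $2b/\log2=\beta\kappa(\Phi)$, so Lemma~\ref{l:grid} applies.
With~$f$ as in that lemma, put
$$ f_*:=\frac{f-\beta c_0(\Psi)}{|Q|}\quad\text{and}\quad\gamma:=\frac{b^{-4}}{|Q|}, $$
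and note that $|f_*|\le C\beta$.

Given a configuration~$\theta$, a site~$x$ is a \emph{fault} if $\Theta(\sigma^x\theta)\ne0$.
It is \emph{regular} if $\sigma^x\theta\in U^+\cup U^-$, \emph{good} if $\sigma^x\theta\in U^s$, and \emph{bad} if it is not good.
We use the following facts.
\begin{itemize}
\item A fault is not regular, and hence it is bad.
\item A regular site adjacent to a good site is good, since the piece containing it can be read from either site.
\item There is~$r_0$ such that every site that is not regular lies within distance~$r_0$ of a fault.
This follows from Proposition~\ref{p:encoding}(2) by compactness.
\end{itemize}
The \emph{collar} of a finite set~$V$ is the set of sites within distance~$r_1$ of both~$V$ and its complement.
It has at most~$C|\partial V|$ elements.
Let~$n_V(\theta)$ be the number of faults in~$V$, let~$m_V(\theta)$ be the number of bad sites in~$V$, and let~$t_V(\theta)$ be the number of bad sites in the collar of~$V$.

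\subsection{Partition functions}
We write $\theta'\sim_V\theta$ if~$\theta'$ and~$\theta$ agree outside~$V$.

\begin{lemm}
\label{l:upper}
If~$K$ is sufficiently large, depending only on the objects of Proposition~\ref{p:encoding}, then for every finite~$V$ and every~$\theta$,
$$ \sum_{\theta'\sim_V\theta}\exp\Bigl(-\beta H_V+\tfrac12\beta Jn_V+\gamma m_V\Bigr)(\theta')\le\exp\bigl(f_*|V|+\beta K|\partial V|+e^{-\beta}|V|\bigr). $$
\end{lemm}

\begin{proof}
Fix~$\theta'$.
Call \emph{block} a translate of~$Q$ on which~$\theta'$ shows some~$P_a$, whose sites are all regular, and which is contained in~$V$ together with all the sites adjacent to it.
Two blocks that intersect or touch both lie within distance~$r_1$ of a regular site, so they are tiles of a common packing.
Hence distinct blocks are disjoint, and blocks that touch share a full face and have compatible labels.
Let~$D$ be the set of sites of~$V$ that are in no block, and put $k_V:=\sum_{x\in V}\Xi(\sigma^x\theta')$.

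If $\Xi(\sigma^x\theta')=0$, and $x+B_{r_0+L}$ is contained in~$V$ and has no fault, then~$x$ lies in a block.
Therefore
\begin{equation}
\label{e:D}
|D|\le C_1(n_V+k_V+|\partial V|).
\end{equation}
Group the blocks according to their position modulo the lattice of the translates~$Q_z$.
Each group is a translate of some~$Q_{S_i}$, and its labels form an admissible pattern~$\omega_i$ on~$S_i$.
A face of a block that is not shared with another block is adjacent to a site of~$D$.
Thus
$$ \sum_i|\partial S_i|\le2d|D|,\qquad|Q|\sum_i|S_i|=|V|-|D|,\qquad m_V\le|D|+|Q|\sum_iM(\omega_i). $$
A window $x+B_r$ that meets~$V$ either meets~$D$, or is covered by blocks.
In the second case these blocks all belong to one group, since the window is connected.
So Proposition~\ref{p:encoding}(3) gives
$$ H_V(\theta')\ge Jn_V+Kk_V+c_0(\Psi)\frac{|V|}{|Q|}+c_1(\Psi)\sum_iN(\omega_i)-C|D|. $$
Using $J\ge2K$ and~\eqref{e:D}, the exponent of the term indexed by~$\theta'$ is at most
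$$ -\beta c_0(\Psi)\frac{|V|}{|Q|}+\beta K|\partial V|+\Bigl(C-\frac K{C_1}\Bigr)\beta|D|+\sum_i\bigl(-bN(\omega_i)+b^{-4}M(\omega_i)\bigr). $$

A finite set has at most one partition into translates of~$Q$, so~$D$ determines the positions of the blocks.
Given~$D$, the configuration~$\theta'$ is determined by~$\theta'|_D$ and the patterns~$\omega_i$.
There are at most~$|F|^{|D|}$ choices for~$\theta'|_D$, and we sum over the~$\omega_i$ using~\eqref{e:grid upper}.
Since $f>0$ and $b\le C\beta$, the sum in the statement is at most
$$ \exp\bigl(f_*|V|+\beta K|\partial V|\bigr)\sum_{D\subset V}\exp\bigl((C-K/C_1)\beta|D|\bigr). $$
If $K\ge C_1(C+1)$, then the last sum is at most $(1+e^{-\beta})^{|V|}$.
\end{proof}

We fix such a~$K$.
The point of the next lemma is that~$J$ enters only through the bad sites of the collar.

\begin{lemm}
\label{l:lower}
For every finite~$V$ and every~$\theta$,
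$$ Z_V(\theta):=\sum_{\theta'\sim_V\theta}e^{-\beta H_V(\theta')}\ge\exp\bigl(f_*|V|-C\beta K|\partial V|-\beta Jd\,t_V(\theta)\bigr). $$
\end{lemm}

\begin{proof}
Define~$\theta^0$ by writing the void~$*_s$ at every site of~$V$, except at the sites covered by an occurrence in~$\theta$ of some~$P_a$ that is not contained in~$V$.
Every site of~$V$ at distance greater than~$L$ from the complement of~$V$ receives this void.

Let~$x$ be a site whose window $x+B_r$ meets~$V$.
If~$x$ is not in the collar, then~$\theta^0$ is equal to~$*_s$ on the whole window, so~$x$ is not a fault of~$\theta^0$.
If~$x$ is good for~$\theta$, then~$\theta$ agrees on $x+B_{r_1}$ with a legal configuration~$\tau$ of sign~$s$.
The same operation applied to~$\tau$ replaces the tiles contained in~$V$ by voids, so it gives a legal configuration.
That configuration agrees with~$\theta^0$ on $x+B_r$, so again~$x$ is not a fault of~$\theta^0$.
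Thus at most~$t_V(\theta)$ of these sites~$x$ are faults of~$\theta^0$.

Let~$S$ be the set of~$z$ such that~$Q_z$ is at distance greater than $L+2r$ from the complement of~$V$.
Then $0\le|V|-|Q||S|\le C|\partial V|$ and $|\partial S|\le C|\partial V|$.
Given an admissible pattern~$\omega$ on~$S$ with $M(\omega)=0$, define~$\theta^\omega$ from~$\theta^0$ by writing~$P_{\omega_z}$ on~$Q_z$ for each~$z$ in~$S$.
A window that meets~$Q_S$ sees only these tiles and voids of sign~$s$, and these are part of a packing.
So no new fault is created, and~$\Xi$ vanishes on the windows contained in~$Q_S$.
At most~$C|\partial V|$ other windows meet~$V$.
By Proposition~\ref{p:encoding}(3),
$$ H_V(\theta^\omega)\le c_0(\Psi)|S|+c_1(\Psi)N(\omega)+CK|\partial V|+Jd\,t_V(\theta). $$
The lemma follows by summing over~$\omega$, using~\eqref{e:grid lower} and $|f_*|\le C\beta$.
\end{proof}

Let~$\rho$ be any Gibbs measure for~$\beta\cdot\Phi$.
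For $\theta'\sim_V\theta$ we have $Z_V(\theta)=Z_V(\theta')$, so we can apply Lemma~\ref{l:lower} at~$\theta'$ to each term of the conditional expectation given the coordinates outside~$V$.
Together with Lemma~\ref{l:upper}, this gives for every finite~$V$
\begin{equation}
\label{e:master}
\int\exp\Bigl(\beta J\bigl(\tfrac12n_V-d\,t_V\bigr)+\gamma m_V\Bigr)\,d\rho\le\exp\bigl(C_2\beta K|\partial V|+e^{-\beta}|V|\bigr).
\end{equation}

\subsection{Proofs of Theorem~\ref{t:main} and the Main Lemma}
The proof of the Main Lemma is given after the following deterministic lemma.

\begin{lemm}
\label{l:density}
There is $\delta>0$, depending only on the objects of Proposition~\ref{p:encoding}, such that the following holds for every sufficiently large integer~$R$.
If the origin is bad for~$\theta$ and $m_{B_R}(\theta)<\delta R^d$, then there is a nonempty subset~$V$ of~$B_R$ such that
\begin{equation}
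\label{e:contour}
\tfrac12n_V(\theta)-d\,t_V(\theta)\ge\delta|\partial V|.
\end{equation}
\end{lemm}

\begin{proof}
Let~$X$ be the set of sites within distance~$r_1$ of a bad site.
Put
$$ r_2:=r_0+r_1+1,\qquad V_j:=X\cap B_{jr_2},\qquad v_j:=|V_j|. $$
Each~$V_j$ contains the origin.
For $j\ge1$, call a bond of~$\partial V_j$ \emph{inner} if it has a site in~$V_{j-1}$, and \emph{outer} otherwise.
There are at most $2d(v_j-v_{j-1})$ outer bonds.

An inner bond joins a site~$x$ of~$V_{j-1}$ to a site outside~$X$.
So $x+B_{r_1+1}$ contains both bad and good sites, and hence a bad site adjacent to a good one.
That bad site is not regular, so there is a fault within distance~$r_2$ of~$x$.
This fault is bad and lies in~$B_{jr_2}$, so it is in~$V_j$.
Thus there are at most~$Cn_{V_j}$ inner bonds.

If~$x$ is a bad site in the collar of~$V_j$, then $x+B_{r_1}$ is contained in~$X$ and contains a bond of~$\partial V_j$.
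Both sites of this bond are in~$X$, so it is outer.
Thus $t_{V_j}\le C(v_j-v_{j-1})$.
Combining these estimates, we obtain
$$ \tfrac12n_{V_j}-d\,t_{V_j}\ge|\partial V_j|/C_3-C_3(v_j-v_{j-1}). $$

Put $j_0:=\lfloor(R-r_1)/r_2\rfloor$, take $\delta\le1/(2C_3)$, and suppose that~\eqref{e:contour} fails for $V_1,\ldots,V_{j_0}$.
By the isoperimetric inequality $|\partial V|\ge|V|^{1-1/d}$, see~\cite{LW49}, for $1\le j\le j_0$ we have
$$ v_j-v_{j-1}\ge v_j^{1-1/d}/(2C_3^2). $$
By concavity of $v\mapsto v^{1/d}$, this implies $v_j^{1/d}-v_{j-1}^{1/d}\ge1/(2dC_3^2)$.
Therefore
$$ \bigl(j_0/(2dC_3^2)\bigr)^d\le v_{j_0}\le|B_{r_1}|\,m_{B_R}(\theta)<|B_{r_1}|\,\delta R^d. $$
This is a contradiction if~$\delta$ is small enough and~$R$ is large.
\end{proof}

\begin{proof}[Proof of the Main Lemma]
Fix $J\ge2K$ such that $J\delta\ge C_2K+3$.
This completes the definition of~$\sU$.
Put $R:=\lceil\beta^6\rceil$, and take~$\beta$ so large that $e^{-\beta}|B_R|\le1$.

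By~\eqref{e:master} and Markov's inequality, for each nonempty subset~$V$ of~$B_R$ the event~\eqref{e:contour} has probability at most $\exp(-2\beta|\partial V|)$.
A finite set is determined by its boundary, so there are at most $(d|B_{R+1}|)^j$ subsets~$V$ of~$B_R$ with $|\partial V|=j$.
For large~$\beta$, the probability that~\eqref{e:contour} holds for some such~$V$ is thus at most
$$ \sum_{j\ge1}\bigl(d|B_{R+1}|e^{-2\beta}\bigr)^j\le\tfrac12e^{-\beta}. $$

Next apply~\eqref{e:master} with $V=B_R$.
We have $t_{B_R}\le CR^{d-1}$, and $\gamma\ge\beta^{-4}/C$ because $b\le C\beta$.
So for large~$\beta$,
$$ \rho\bigl(m_{B_R}\ge\delta R^d\bigr)\le\exp\bigl(R^{d-1}(-\delta\beta^2/C+CJ\beta)+1\bigr)\le\tfrac12e^{-\beta}. $$
By Lemma~\ref{l:density}, the origin is good outside these two events.
That is, $\rho(U^s)\ge1-e^{-\beta}$.

Finally, if~$|F|$ is large in terms of~$d$ and~$r$, then the element $J\Theta+K\Xi+\frac12\Psi_*$ of~$\sU$ is a nearest-neighbor interaction.
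\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By the Main Lemma, each~$\Phi$ in~$\sU$ diverges along the sequence $(\ell/\kappa(\Phi))_{\ell\in\N}$, so it is chaotic.

Now let $\beta_\ell\to+\infty$ be arbitrary.
For $n\ge1$, let~$G_n^+$ (resp.~$G_n^-$) be the set of real numbers~$x$ such that, for some $\ell\ge n$, the distance from~$\beta_\ell x$ to the even (resp.\ odd) integers is less than~$\frac14$.
These sets are open, and each of them occupies at least a quarter of the length of every bounded interval.
So they are dense, and by the Lebesgue density theorem they have full measure.
Hence $G:=\bigcap_n(G_n^+\cap G_n^-)$ is residual and has full measure.

Let~$\Phi$ in~$\sU$ satisfy $\kappa(\Phi)\in G$, and for each~$\ell$ let~$\rho_\ell$ be any Gibbs measure for~$\beta_\ell\cdot\Phi$.
The Main Lemma with $\eta=\frac14$ gives
$$ \limsup_{\ell\to+\infty}\rho_\ell(U^+)=\limsup_{\ell\to+\infty}\rho_\ell(U^-)=1. $$
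Since~$U^+$ and~$U^-$ are disjoint and clopen, $\Phi$ diverges along~$(\beta_\ell)_{\ell\in\N}$.
If a linear subspace~$\sL$ meets~$\sU$, then~$\kappa|_{\sL}$ is a nonzero linear form, so $\kappa^{-1}(G)\cap\sL$ is residual and has full measure in~$\sL$.
This proves part~(2).
Applied to $\sL=\R\Phi$, it shows that every~$\Phi$ in~$\sU$ is sensitive.
\end{proof}

\begin{rema}
\label{r:optimal}
The hypothesis $d\ge2$ is necessary, by~\cite{Bre03}.
In part~(2) of Theorem~\ref{t:main} an exceptional set must be allowed, because by compactness every interaction has a convergent sequence of Gibbs measures at temperatures going to zero.

Openness cannot be extended from~$\sI(F,r)$ to the space of Lipschitz potentials.
Indeed, the closure of the finite-range interactions in that space is a separable Banach space.
On it, the function $\Phi\mapsto\min_\nu\int\Phi\,d\nu$, with the minimum taken over invariant probability measures, is concave and continuous.
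By Mazur's theorem, such a function is G\^ateaux differentiable on a dense set~\cite{Phe93}.
At a point of differentiability the minimizing measure is unique, and the translation invariant Gibbs measures converge to it as $\beta\to+\infty$.
So every finite-range interaction is a limit, in the Lipschitz norm, of potentials that are not chaotic.
\end{rema}

\begin{thebibliography}{BBDT22}

\bibitem[BBDT22]{BBDT22}
S.~Barbieri, R.~Bissacot, G.~Dalle Vedove, and P.~Thieullen.
Zero-temperature chaos in bidimensional models with finite-range potentials.
arXiv:2208.10346.

\bibitem[BGT18]{BGT18}
R.~Bissacot, E.~Garibaldi, and P.~Thieullen.
Zero-temperature phase diagram for double-well type potentials in the summable variation class.
\emph{Ergodic Theory Dynam. Systems} 38 (2018). arXiv:1512.08071.

\bibitem[Br\'e03]{Bre03}
J.~Br\'emont.
Gibbs measures at temperature zero.
\emph{Nonlinearity} 16 (2003), 419--426.

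\bibitem[CH10]{CH10}
J.-R.~Chazottes and M.~Hochman.
On the zero-temperature limit of Gibbs states.
\emph{Comm. Math. Phys.} 297 (2010), 265--281.

\bibitem[CS20]{CS20}
J.-R.~Chazottes and M.~Shinoda.
On the absence of zero-temperature limit of equilibrium states for finite-range interactions on the lattice~$\Z^2$.
arXiv:2010.08998.

\bibitem[CR15]{CR15}
D.~Coronel and J.~Rivera-Letelier.
Sensitive dependence of Gibbs measures at low temperatures.
\emph{J. Stat. Phys.} 160 (2015). arXiv:1411.3309.

\bibitem[CR23]{CR23}
D.~Coronel and J.~Rivera-Letelier.
Robust sensitive dependence of geometric Gibbs states for analytic families of quadratic maps. 2023.

\bibitem[DRS12]{DRS12}
B.~Durand, A.~Romashchenko, and A.~Shen.
Fixed-point tile sets and their applications.
\emph{J. Comput. System Sci.} 78 (2012), 731--764.

\bibitem[vER07]{vER07}
A.~C.~D.~van Enter and W.~M.~Ruszel.
Chaotic temperature dependence at zero temperature.
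\emph{J. Stat. Phys.} 127 (2007), 567--573.

\bibitem[GS25]{GS25}
L.~Gayral and M.~Sablik.
Non-robustness of the zero-temperature-limit Gibbs measures to perturbations of the potential.
arXiv:2507.18325.

\bibitem[GST23]{GST23}
L.~Gayral, M.~Sablik, and S.~Taati.
Characterisation of the set of ground states of uniformly chaotic finite-range lattice models.
arXiv:2302.07326.

\bibitem[Geo11]{Geo11}
H.-O.~Georgii.
\emph{Gibbs measures and phase transitions}.
Second edition, De Gruyter, 2011.

\bibitem[Giu84]{Giu84}
E.~Giusti.
\emph{Minimal surfaces and functions of bounded variation}.
Birkh\"auser, 1984.

\bibitem[LW49]{LW49}
L.~H.~Loomis and H.~Whitney.
An inequality related to the isoperimetric inequality.
\emph{Bull. Amer. Math. Soc.} 55 (1949), 961--962.

\bibitem[Oll09]{Oll09}
N.~Ollinger.
Tiling the plane with a fixed number of polyominoes.
In \emph{Language and Automata Theory and Applications}, Lecture Notes in Comput. Sci. 5457, Springer, 2009.

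\bibitem[Phe93]{Phe93}
R.~R.~Phelps.
\emph{Convex functions, monotone operators and differentiability}.
Second edition, Lecture Notes in Math. 1364, Springer, 1993.

\end{thebibliography}

\end{document}
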